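\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\ee}{\varepsilon}
\newcommand{\dd}{\delta}
\newcommand{\I}{\mathcal{I}}
\newcommand{\sq}{\operatorname{sq}}

\begin{document}
\title{Complemented subspaces of the Stopping Time space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every set $A\subseteq\nn$ we attach a complemented subspace $X_A$ of the stopping time space $S^1$. The spaces $X_A$ and $X_{A'}$ are isomorphic exactly when $A$ and $A'$ differ by a finite set, and $X_A$ has no unconditional basis when $A$ and its complement are infinite. Thus $S^1$ has continuum many complemented subspaces, and they cannot be classified by Borel real invariants. In the opposite direction, we show that $\ell_1$ is the only infinite dimensional complemented subspace of $S^1$ with finite cotype.
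\end{abstract}

\maketitle

\section{Introduction.}
The stopping time space $S^1$ is the completion of the finitely supported functions on the dyadic tree $2^{<\nn}$ under the norm
\[\|x\|=\sup\Big\{\sum_{s\in E}|x(s)|:\ E\text{ is an antichain}\Big\}.\]
H. P. Rosenthal proposed it as a counterpart of $L^1$ with an unconditional basis. It has many subspaces; for instance, G. Schechtman found every $\ell_p$ in it (see \cite{D}). Its complemented subspaces are more constrained. H. Bang and E. Odell \cite{BO1,BO2} proved that $S^1$ has the Dunford--Pettis property and is primary. D. Apatsidis \cite{A} characterized the operators which preserve a copy of $S^1$ and deduced that a complemented subspace containing $S^1$ is isomorphic to $S^1$. He presented this work as a step towards the isomorphic classification of the complemented subspaces. T. Kania and R. Lechner \cite{KL} later proved factorization theorems for a wider class of stopping time spaces.

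The obvious complemented subspaces are those spanned by subsets of the basis. They include $c_0$, $\ell_1$ and $(\sum\ell_\infty^n)_{\ell_1}$. Inside these three spaces nothing else occurs. For the last one this is due to J. Bourgain, P. Casazza, J. Lindenstrauss and L. Tzafriri \cite{BCLT}, who showed that its infinite dimensional complemented subspaces are isomorphic to $\ell_1$ or to the whole space. This leads to two problems.

\noindent\textit{Problem 1.} Is every complemented subspace of $S^1$ isomorphic to the span of a subset of the basis? Can the isomorphism types be listed?

\noindent\textit{Problem 2.} Which complemented subspaces of $S^1$ are isomorphic to $\ell_1$?

Our main result answers the first problem negatively.

\begin{thm}\label{t1}
There is a family $(X_A)_{A\subseteq\nn}$ of complemented subspaces of $S^1$, all with the Schur property, such that the following hold.
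\begin{itemize}
\item[(i)] $X_A$ is isomorphic to a complemented subspace of $X_{A'}$ if and only if $A\setminus A'$ is finite.
\item[(ii)] $X_A$ is isomorphic to $X_{A'}$ if and only if $A\triangle A'$ is finite.
\item[(iii)] If $A$ and $\nn\setminus A$ are infinite, then $X_A$ has no unconditional basis.
\end{itemize}
\end{thm}

In particular, the classical question whether complemented subspaces inherit an unconditional basis \cite[Section 1.d]{LT} has a negative answer already in $S^1$. We record two further consequences.

\begin{cor}\label{c1}
The space $S^1$ has continuum many complemented subspaces without an unconditional basis, none of which embeds complementably in another.
\end{cor}

\begin{cor}\label{c2}
No Borel real function on the Effros Borel space of subspaces of $S^1$ is a complete isomorphism invariant for the complemented ones.
\end{cor}

Our second result solves Problem 2, and shows that examples of this kind must contain the spaces $\ell_\infty^n$ uniformly.

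\begin{thm}\label{t2}
Every infinite dimensional complemented subspace of $S^1$ with finite cotype is isomorphic to $\ell_1$.
\end{thm}

\begin{cor}\label{c3}
The space $S^1$ does not contain uniformly complemented, uniformly isomorphic copies of the spaces $\ell_2^n$.
\end{cor}

Theorem \ref{t1} has two ingredients. The first is a family of operators between tree spaces, indexed by pairs $\theta>\theta'$ and closed under composition, which retain a random window of each branch. They preserve the height of the tree in the ordinal sense, yet are singular. Operators with a comparable behaviour on $C(\omega^\alpha)$ were found by D. Alspach \cite{Al}. The second is a strictly triangular idempotent on $\ell_1$, which assembles these operators into a projection. It is an analogue of D. Larson's idempotents in nest algebras \cite{La}. Its construction was suggested by J. Whitehead's theorem on idempotent ideals \cite{W}, and it uses the standard retraction for Besov spaces \cite{Pe}. Part (iii) also uses a theorem of P. Casazza and N. Kalton \cite{CK}.

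For Theorem \ref{t2} we lift the projection through a quotient map from $\ell_1$. Sudakov's minoration allows us to lift Gaussian sums, a property studied by G. Pisier (see \cite{Pi}), and a minimax argument of Maurey's type gives a lifting on each branch. The main difficulty is to make the liftings agree on common initial segments. For this we borrow doubling and multiplicative updates from online algorithms, and we use Parrott's theorem as in the proof of Arveson's distance formula.

Section 2 contains the notation. The spaces $X_A$ are defined in Section 3, and Theorem \ref{t1} is proved in Section 4. Section 5, which is independent of Sections 3 and 4, proves Theorem \ref{t2} and Corollary \ref{c3}.

\section{Preliminaries.}
\subsection{Forests.}
A \textit{forest} is a countable partially ordered set $(D,\sqsubseteq)$ in which each set $\I(s)=\{t:t\sqsubseteq s\}$ is a finite chain. The \textit{successors} of $s$ are all the nodes strictly above $s$. A set is \textit{hereditary} if it contains $\I(s)$ whenever it contains $s$. Numbering immediate successors and using the map $(n_1,\dots,n_k)\mapsto0^{n_1}1\cdots0^{n_k}1$, we see that every forest is order isomorphic to a subset of $2^{<\nn}$.

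\subsection{The spaces $S^1(D)$.}
Scalars are real. For a forest $D$ we define $S^1(D)$ by the same formula as $S^1$ and denote its basis by $(e_s)$. It is isometric to the span of a subset of the basis of $S^1$, so it is $1$-complemented in $S^1$. Unions of mutually incomparable forests correspond to $\ell_1$-sums. A \textit{chain vector} is a vector supported in some $\I(s)$ with $\|x\|_\infty\le1$.

For a positive measure $\mu$ on $2^\nn$, we write $\mu(t)$ for the measure of the set of branches through $t$. We say that $\mu$ \textit{dominates} $y$ if $|y(t)|\le\mu(t)$ for all $t$. We put $0/0=0$.

\begin{lem}\label{basic}
The following hold.
\begin{enumerate}
\item[(i)] Every $y\in S^1$ is dominated by a measure of mass $\|y\|$. If $\mu$ dominates $y$ and $y$ is supported on nodes extending $t$, then $\|y\|\le\mu(t)$.
\item[(ii)] If $\mu$ dominates $y$ and $y$ is supported in $2^{\leqslant m}$, then
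\[y=\sum_{s\in2^m}\mu(s)\sum_{t\sqsubseteq s}\frac{y(t)}{\mu(t)}e_t.\]
Hence a seminorm on $c_{00}(D)$ which is at most $c$ on chain vectors is at most $c\|\cdot\|$.
\item[(iii)] For any $\mu$, $y\in S^1$ and $a>0$, the set of branches containing a node $t$ with $|y(t)|>a\mu(t)$ has measure at most $\|y\|/a$.
\item[(iv)] If $x_k\in S^1(D)$, $g_k\in S^1(D)^*$, the sets $E_k$ are disjoint and $y_k=x_k1_{E_k}$, then
\[\Big\|\sum y_k\Big\|\le\max_\pm\Big\|\sum\pm x_k\Big\|,\qquad \Big|\sum g_k(y_k)\Big|\le\max_\pm\Big\|\sum\pm g_k\Big\|\Big\|\sum y_k\Big\|.\]
\end{enumerate}
\end{lem}

\begin{proof}
The norm of the part of $y$ on the nodes extending $t$ is at least the sum of the corresponding norms for the two immediate successors of $t$. So the mass $\|y\|$ can be distributed from the root upwards, which gives the measure in (i). The rest of (i) and (ii) are immediate. For (iii), the minimal such nodes form an antichain. For (iv), average over independent signs.
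\end{proof}

\section{Projections associated to sets of integers.}
We begin with the triangular idempotent.

\begin{lem}\label{idem}
There are a countable set $\Theta$, a map $\theta:\Theta\to(0,1)$ and a bounded operator $p\ne0$ on $\ell_1(\Theta)$ such that $p^2=p$ and the matrix entry $p(u,v)$ vanishes unless $\theta(u)<\theta(v)$.
\end{lem}

\begin{proof}
We may let $\theta$ take values in $\rr$. Let $0<\dd<1/2$. In this proof $C$ denotes absolute constants. For $k\ge1$ let $E_k$ be convolution on $L^1(\rr)$ with $\dd^{-k}1_{[-\dd^k,0]}$, and let $E_k=0$ for $k\le0$. Then $\|E_kE_l-E_{\min(k,l)}\|\le\dd^{|k-l|}$ for $k\ne l$. Put
\[\Delta_k=E_k-E_{k-1},\qquad \Gamma_k=E_{k+1}-E_{k-2},\qquad \ee_j=\min(1,\dd^{|j|-2}).\]
Expanding the products, we get
\begin{equation}\label{lp}
\|\Delta_k\Gamma_l\|+\|\Delta_k\Delta_l\|\le C\ee_{k-l},\qquad\|\Gamma_k\Delta_k-\Delta_k\|\le C\dd.
\end{equation}
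Let $\eta_k=\dd^{k+1}$ and $\Theta_k=\eta_k\mathbb Z$. Define contractions $R_k:L^1\to\ell_1(\Theta_k)$ and $J_k:\ell_1(\Theta_k)\to L^1$ by
\[R_kf(u)=\int_u^{u+\eta_k}f,\qquad J_ke_v=\eta_k^{-1}1_{[v-\eta_k,v]}.\]
The operator $J_kR_k$ changes the indicator of an interval only within distance $2\eta_k$ of its endpoints. Therefore
\begin{equation}\label{disc}
\|J_kR_k\Delta_k-\Delta_k\|\le C\dd.
\end{equation}

Let $\Theta$ be the disjoint union of the $\Theta_k$, $k\ge1$, and let $\theta(v)$ be the real number $v$. The operators on $\ell_1(\Theta)$ whose entries vanish unless $\theta(u)<\theta(v)$ form a closed algebra $\mathcal A$. Let $a$ be the operator with blocks $a_{kl}=R_k\Delta_k\Gamma_lJ_l$. By \eqref{lp}, $\|a\|\le C$. The function $\Delta_k\Gamma_lJ_le_v$ is supported in $(-\infty,v]$, so $a\in\mathcal A$. The block $a_{11}=R_1E_1E_2J_1$ is positive and preserves mass, so $\|a\|\ge1$.

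Since $\sum_i\Delta_i\Gamma_l=\Gamma_l$, we have
\[(a^2-a)_{kl}=\sum_iR_k\Delta_k(\Gamma_iJ_iR_i\Delta_i-\Delta_i)\Gamma_lJ_l.\]
By \eqref{lp} and \eqref{disc}, the $i$-th term has norm at most
\[C\min(\dd,\ee_{k-i},\ee_{i-l})\le C(\dd\,\ee_{k-i}\,\ee_{i-l})^{1/3}.\]
Summing over $k$ and $i$ gives $\|a^2-a\|\le C\dd^{1/3}$. For small $\dd$, the binomial series defines
\[p=a+\big(a-\tfrac12\big)\big((1+4(a^2-a))^{-1/2}-1\big)\in\mathcal A.\]
Then $(2p-1)^2=1$ and $\|p-a\|<1$, so $p$ is a nonzero idempotent.
\end{proof}

We fix such $\Theta,\theta,p$ and turn to the forests. Let $n\ge1$, let $B\subseteq\nn$, and let $H=(H_M)_{M\in B}$ be positive integers. The forest $D(n,B,H)$ consists of all
\[s=\big((M_1,w_1),\dots,(M_r,w_r)\big),\qquad1\le r\le n,\]
where $M_i\in B$ and the $w_i$ are finite sequences of positive integers, called \textit{letters}. We require that $|w_i|=H_{M_i}$ for $i<r$, that $1\le|w_r|\le H_{M_r}$, and that the concatenation $w_1\cdots w_r$ is strictly increasing. We call $(M_i,w_i)$ a \textit{round} of \textit{type} $M_i$. The node $s$ is said to lie in round $r$ and to have type $M_r$. The nodes below $s$ are obtained by deleting final letters, together with the rounds that become empty. Thus the nodes of $\I(s)$ correspond to the letters of $s$.

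Put
\[b_1=2,\qquad b_M=Mb_{M-1}^{M-1},\qquad \ell_M(\theta)=b_M^{\,1+\lfloor M\theta\rfloor}\quad(0<\theta<1).\]
Then $b_M\le\ell_M(\theta)\le b_M^M$. For $A\subseteq\nn$ let
\[D^{A,n}_\theta=D\big(n,\ A\cup\{1,\dots,n\},\ (\ell_M(\theta))_M\big).\]

Let $\theta>\theta'$ and $\omega\in[0,1)^n$. The $\ell_M(\theta)$ positions of a round of type $M$ split into $m=\ell_M(\theta)/\ell_M(\theta')$ consecutive \textit{windows} of length $\ell_M(\theta')$. In round $i$ we select window number $\lfloor m\omega_i\rfloor+1$. If the last letter of $s\in D^{A,n}_\theta$ lies in a selected window, we put $T^\omega e_s=e_{s'}$, where $s'\in D^{A,n}_{\theta'}$ is obtained by keeping the types and only those letters which lie in selected windows. Otherwise we put $T^\omega e_s=0$. Since $T^\omega$ sends chain vectors to chain vectors, it is a contraction. We define
\[T_{\theta',\theta}=\int_{[0,1)^n}T^\omega\,d\omega:\ S^1(D^{A,n}_\theta)\to S^1(D^{A,n}_{\theta'}).\]
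A uniformly chosen window of a uniformly chosen window is again uniformly chosen, and the choices in different rounds are independent. Hence
\begin{equation}\label{semi}
T_{\theta'',\theta'}T_{\theta',\theta}=T_{\theta'',\theta}\qquad(\theta>\theta'>\theta'').
\end{equation}

On $Y_{A,n}=\big(\sum_{v\in\Theta}S^1(D^{A,n}_{\theta(v)})\big)_{\ell_1}$ let $P_{A,n}$ be the operator whose $(u,v)$ entry is
\[p(u,v)\,T_{\theta(u),\theta(v)}\]
when $p(u,v)\ne0$, and is zero otherwise. Its norm is at most $\|p\|$. By \eqref{semi} and $p^2=p$, it is a projection. Let $X_{A,n}$ be its range.

\begin{defn}
We set $Y_A=(\sum_nY_{A,n})_{\ell_1}$ and $P_A=\bigoplus_nP_{A,n}$. The space $X_A=(\sum_nX_{A,n})_{\ell_1}$ is the range of $P_A$.
\end{defn}

\begin{prop}\label{easy}
The space $X_A$ has the Schur property and is isometric to a complemented subspace of $S^1$. If $A\setminus A'$ is finite, then $X_A$ embeds complementably in $X_{A'}$. If $A\triangle A'$ is finite, then the two spaces are isomorphic.
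\end{prop}

\begin{proof}
We have $Y_A=S^1(D)$ for a forest $D$ without infinite chains. Such a space is built by repeatedly taking $\ell_1$-sums and adding one dimension, so it has the Schur property.

Let $A\setminus A'$ be finite and fix $n$. For all large $n'$ we have $D^{A,n}_\theta\subseteq D^{A',n'}_\theta$ for every $\theta$. The coordinate projections commute with the operators $T^\omega$, because these preserve the number of rounds and their types. Thus $X_{A,n}$ is $1$-complemented in $X_{A',n'}$ for all large $n'$. It follows that $\ell_1(X_A)$ embeds complementably in $X_{A'}$. Taking $A'=A$, Pe\l czy\'nski's decomposition method gives $X_A\approx\ell_1(X_A)$. A second application of the method gives the last assertion.
\end{proof}

\section{Distinguishing the spaces $X_A$.}
A \textit{scale} is a triple $(B,h,H)$, where $B\subseteq\nn$ is infinite and $h_M,H_M$ are integers with $b_M\le h_M\le H_M\le b_M^M$ for $M\in B$.

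\begin{defn}
A system of order $n$ and constant $\ee$ for the scale $(B,h,H)$ in a Banach space $X$ is a family $(x_s,f_s)_{s\in D(n,B,H)}$ in $X\times X^*$ such that the following hold for every node $s$ of type $M$ and all signs.
\begin{enumerate}
\item[(S1)] $\|\sum_{t\sqsubseteq s}\pm x_t\|\le1$.
\item[(S2)] $\|f_s\|\le1$, and $f_s\to0$ weak$^*$ when the last letter of $s$ tends to infinity while everything else is fixed.
\item[(S3)] $\|\sum_t\pm f_t\|\le h_M$, where $t$ ranges over the nodes of $\I(s)$ lying in the same round as $s$.
\item[(S4)] $f_s(x_s)\ge\ee h_M/H_M$.
\end{enumerate}
We say that $X$ supports the scale if, for some $\ee>0$, it has systems of every order with constant $\ee$.
\end{defn}

This property passes from a space to every space in which it embeds complementably. It is also preserved when $B$ is replaced by an infinite subset.

\begin{prop}\label{yes}
If $A$ is infinite, then $X_A$ supports a scale $(A,h,H)$.
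\end{prop}

\begin{proof}
Fix $u,v$ with $p(u,v)\ne0$. Put $H_M=\ell_M(\theta(v))$, $h_M=\ell_M(\theta(u))$ and $T=T_{\theta(u),\theta(v)}$. For $s\in D(n,A,H)\subseteq D^{A,n}_{\theta(v)}$, let $\phi_s$ be the sum of the functionals $e_t^*$ over the support of $Te_s$. The nodes of this support have equal length, so $\|\phi_s\|=1$. They have the same last letter, round and type as $s$. Hence $(\phi_s)$ satisfies (S2).

The functionals occurring in (S3) are disjointly supported, because the letters of $s$ are distinct. The union of their supports meets each chain in at most $h_M$ nodes. By Lemma \ref{basic}(ii), this gives (S3). Finally, $\phi_s(Te_s)=h_M/H_M$, the probability that the last letter of $s$ is selected.

Regard $e_s$ as a vector of the summand $v$ of $Y_{A,n}$, and $\phi_s$ as a functional on the summand $u$. Then $x_s=P_{A,n}e_s/\|p\|$ and $f_s=\operatorname{sign}(p(u,v))\phi_s$ form a system with constant $|p(u,v)|/\|p\|$.
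\end{proof}

The next lemma is our tool for excluding systems.

\begin{lem}\label{main}
Let the forest $D$ be partitioned into mutually incomparable pieces, let $P$ be a projection on $S^1(D)$, and let $(B,h,H)$ be a scale. Let $\mathcal F$ be a family of finite subsets of $D$ which contains $\varnothing$ and a superset of each finite set. Assume the following.
\begin{itemize}
\item[$(*)$] For every union $G$ of finitely many pieces and every $\dd>0$, there are $M\in B$ and an operator $P'$ on $S^1(D)$ such that
\[\|(P-P')y\|\le\dd\|y\|,\qquad\sum_{k=1}^{H_M}\|P'(y1_{F_k\setminus F_{k-1}})\|\le\dd h_M\|y\|\]
for all $y$ supported in $G$ and all $F_0\subseteq\dots\subseteq F_{H_M}$ in $\mathcal F$.
\end{itemize}
Then the range of $P$ does not support $(B,h,H)$.
\end{lem}

\begin{proof}
Let $(x_s,f_s)$ be a system of order $n$ and constant $\ee$ in the range of $P$. We show that $\ee\le\|P\|/n$. Fix $\dd>0$. We choose the nodes $s_1\sqsubset s_2\sqsubset\cdots$ of a maximal chain of $D(n,B,H)$ one at a time, together with sets $\varnothing=F_0\subseteq F_1\subseteq\cdots$ in $\mathcal F$. Write $x_k=x_{s_k}$ and $g_k=f_{s_k}\circ P$.

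At the start of round $r$, let $G_r$ be the union of the pieces which meet the last set $F_k$ chosen so far. Apply $(*)$ to $G_r$ and $\dd$, obtaining $M_r$ and $P'_r$, and give the round type $M_r$. At step $k$ of this round, use (S2) to choose the new letter so large that
\[|g_k(x1_{F_{k-1}})|\le\dd/H_{M_r}\quad\text{whenever }\|x\|\le1.\]
Then choose $F_k$ so that $|g_k(x_k-x_k1_{F_k})|\le\dd/H_{M_r}$. After the last round, define $G_{n+1}$ in the same way as the other $G_r$.

Put $y_k=x_k1_{F_k\setminus F_{k-1}}$ and $y=\sum y_k$. By (S1) and Lemma \ref{basic}(iv), $\|y\|\le1$. The sets $G_{r+1}\setminus G_r$ are mutually incomparable, so for some $r$
\[\|y1_{G_{r+1}\setminus G_r}\|\le1/n.\]
Fix this $r$ and put $M=M_r$, $P'=P'_r$. Let $k$ range over the steps of round $r$. Write $y_k=y_k'+y_k''$, where $y_k'=y_k1_{G_r}$ and $y_k''$ is supported in $G_{r+1}\setminus G_r$. By (S4) and $g_k=g_k\circ P$,
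\[\ee h_M\le2\dd+\sum_kg_k(y_k'')+\sum_kg_k((P-P')y_k')+\sum_kg_k(P'y_k').\]
By (S3) and Lemma \ref{basic}(iv), the first sum is at most $\|P\|h_M/n$ and the second is at most $\dd\|P\|h_M$. By $(*)$, the third is at most $\dd\|P\|h_M$. Hence $\ee\le2\dd+\|P\|(1/n+2\dd)$, and $\dd$ was arbitrary.
\end{proof}

\begin{prop}\label{no}
The space $X_A$ supports no scale $(B,h,H)$ with $B\cap A=\varnothing$.
\end{prop}

\begin{proof}
We verify $(*)$ for $P_A$. The pieces are the forests $D^{A,n}_{\theta(v)}$, indexed by $(n,v)$, and $\mathcal F$ consists of the finite hereditary sets. Let $G$ and $\dd$ be given, and let $n_0$ bound the indices $n$ occurring in $G$. We obtain $P'$, satisfying the first inequality of $(*)$, by keeping finitely many nonzero entries in the columns belonging to $G$. For these entries we have $\theta(v)-\theta(u)\ge\gamma$ for some $\gamma>0$. Take $M\in B$ larger than $n_0$, $1/\gamma$ and $n_0\|p\|/\dd$.

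By Lemma \ref{basic}(ii) it suffices to prove the second inequality when $y$ is a chain vector, supported in $\I(s)\subseteq D^{A,n}_{\theta(v)}$. The sets $I_k=\I(s)\cap(F_k\setminus F_{k-1})$ are disjoint intervals of $\I(s)$. Consider an operator $T=T_{\theta(u),\theta(v)}$ occurring in $P'$. The vector $T^\omega(y1_{I_k})$ has norm at most $1$, and it vanishes unless $I_k$ meets a selected window. Thus $\sum_k\|T(y1_{I_k})\|$ is at most the expected number of intervals meeting a selected window.

We estimate this number in one round of $s$. Its type $M'$ differs from $M$. If $M'<M$, the round has at most $b_{M-1}^{M-1}\le h_M/M$ letters. If $M'>M$, then $M'\gamma>1$, so the number of windows satisfies
\[m\ge b_{M'}\ge b_M^M\ge H_M.\]
At most $H_M+m$ pairs consisting of an interval and a window intersect. So on average the selected window meets at most $2\le h_M/M$ intervals.

As $s$ has at most $n_0$ rounds, we conclude that
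\[\sum_k\|P'(y1_{I_k})\|\le\|p\|\,n_0h_M/M\le\dd h_M.\qedhere\]
\end{proof}

For part (iii) of Theorem \ref{t1} we use the following form of \cite[Theorem 3.5]{CK}. \textit{Let $Y$ have a $1$-unconditional basis and contain no uniformly complemented copies of the spaces $\ell_2^n$. Then every complemented normalized unconditional basic sequence in $Y$ is equivalent to a complemented, disjointly supported sequence in $Y^N$ for some $N$.} By Corollary \ref{c3}, this applies to $Y=S^1$.

\begin{lem}\label{label}
Let $X$ be a complemented subspace of $S^1$ with a normalized unconditional basis $(u_i)$. There are a forest $D$ and a finite-to-one map $\iota:D\to\nn$ such that $X$ embeds complementably in $S^1(D)$ and
\begin{equation}\label{bdd}
\sup_{s\in D}\Big\|\sum_{i\in\iota(\I(s))}u_i\Big\|<\infty.
\end{equation}
\end{lem}

\begin{proof}
Renorm $X$ so that the basis is $1$-unconditional. By the theorem just quoted, there are a forest $D_0$ and operators $U:X\to S^1(D_0)$, $V:S^1(D_0)\to X$ such that $VU=I$ and the vectors $x_i=Uu_i$ are disjointly supported. Choose finite sets $E_i\subseteq\operatorname{supp}x_i$ with $u_i^*(V(x_i1_{E_i}))\ge1/2$. For $t\in E_i$ put $\phi(t)=|u_i^*(Ve_t)|$. Define
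\[U'u_i=|x_i|1_{E_i},\qquad V'e_t=\phi(t)u_i\quad(t\in E_i),\]
and let $V'e_t=0$ for the remaining $t$. These operators are bounded, by unconditionality and, for $V'$, by averaging over signs. The operator $V'U'$ is diagonal with entries at least $1/2$.

Let $c=1/(4\|U\|)$, and let $E_i'$ consist of those $t\in E_i$ for which the sum of $\phi$ over $E_i\cap\I(t)$ is at least $c$. The functional $\phi1_{E_i\setminus E_i'}$ has sum at most $c$ on every chain, so its value at $|x_i|$ is at most $1/4$. Put $D=\bigcup_iE_i'$ and $\iota=i$ on $E'_i$. Then $x\mapsto V'(1_DU'x)$ is diagonal with entries at least $1/4$, hence invertible. So $X$ embeds complementably in $S^1(D)$.

For $s\in D$, apply $V'$ to the indicator of $\{t\in D_0:t\sqsubseteq s\}$. The result has coefficient at least $c$ at every $u_i$ occurring in \eqref{bdd}. So the supremum there is at most $\|V'\|/c$.
\end{proof}

\begin{prop}\label{dich}
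Let $X$ be a complemented subspace of $S^1$ with an unconditional basis. Then either $X$ supports every scale with $h=H$, or it supports no scale.
\end{prop}

\begin{proof}
Take $D$ and $\iota$ from Lemma \ref{label}. Let $D^{(0)}=D$, let $D^{(\alpha+1)}$ be the set of nodes of $D^{(\alpha)}$ with infinitely many successors in $D^{(\alpha)}$, and take intersections at limit ordinals. In this proof $\omega$ is the first infinite ordinal.

Suppose first that $D^{(\omega n)}\ne\varnothing$ for every $n$, and let $(B,H,H)$ be a scale. Starting above a node of $D^{(\omega n)}$, we define a strictly increasing map $s\mapsto t_s$ from $D(n,B,H)$ to $D$. If $s$ has type $M$ and its last letter occupies position $j$ of round $r$, we require
\[t_s\in D^{(\omega(n-r)+H_M-j)}.\]
At each step infinitely many successors are available, and $\iota$ takes infinitely many values on them. So we can arrange that the numbers $\iota(t_s)$ are distinct along chains, and also distinct for nodes which differ only in their last letter. By \eqref{bdd}, fixed multiples of $u_{\iota(t_s)}$ and $u^*_{\iota(t_s)}$ form a system, with a constant independent of $n$.

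Suppose now that $D^{(\omega n_0)}=\varnothing$ for some $n_0$. The \textit{rank} of a node $t$ is the largest $\alpha$ with $t\in D^{(\alpha)}$. Rank does not increase along chains, and a node has only finitely many successors of its own rank. Split $D$ into the $n_0$ layers $D^{(\omega j)}\setminus D^{(\omega(j+1))}$, and declare nodes in different layers incomparable. This changes the norm by a factor of at most $n_0$.

In the new forest, take as pieces the trees issuing from the minimal nodes. Only finitely many ranks occur in each piece. Let $\mathcal F$ consist of the finite hereditary sets which contain, with each node, all its successors of the same rank. Every finite set lies in a member of $\mathcal F$. Two comparable nodes of equal rank belong to the same members of $\mathcal F$. So if $\rho$ ranks occur in $G$, a chain in $G$ meets at most $\rho$ of the sets $F_k\setminus F_{k-1}$. By Lemma \ref{basic}(ii),
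\[\sum_k\|y1_{F_k\setminus F_{k-1}}\|\le\rho\|y\|\]
for $y$ supported in $G$. Since $h_M\to\infty$, condition $(*)$ holds for every scale with $P=P'=I$. Thus $S^1(D)$ supports no scale, and neither does $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
If $B=A\setminus A'$ is infinite, then $X_A$ supports a scale $(B,h,H)$ by Proposition \ref{yes}, while $X_{A'}$ does not by Proposition \ref{no}. Together with Proposition \ref{easy}, this gives (i) and (ii). If $A$ and $\nn\setminus A$ are infinite, then $X_A$ supports some scale, but not the scale with $B=\nn\setminus A$ and $h_M=H_M=b_M$. Proposition \ref{dich} gives (iii).
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c1} and \ref{c2}]
For the first, let $A$ range over an almost disjoint family of continuum many infinite sets. For the second, regard all the $X_A$ as subspaces of $Y_\nn\subseteq S^1$. Then $X_A$ is the closed span of the vectors $P_\nn e_t$ with $e_t\in Y_A$, so $A\mapsto X_A$ is Borel. A complete invariant would give a Borel function of $A$ whose level sets are the classes of equality modulo finite sets. By the zero-one law it would be constant almost everywhere. This is impossible, since the classes are countable.
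\end{proof}

\section{Complemented subspaces of finite cotype.}
In this section $P$ is a projection of $S^1$ onto a space $X$ of finite cotype. By theorems of Maurey and Pietsch \cite[Chapters 2 and 11]{DJT}, there are $2\le q<\infty$ and $\kappa$ such that for every finite set $F$ and every $u:\ell_\infty(F)\to X$ there is a probability $\lambda$ on $F$ with
\begin{equation}\label{pietsch}
\|ua\|\le\kappa\|u\|\|a\|_{L^q(\lambda)}.
\end{equation}
We write $\lambda_s$ for such a probability when $u$ is the restriction of $P$ to the vectors supported in $\I(s)$. The letter $C$ now denotes constants depending only on $\|P\|$, $q$ and $\kappa$. We fix a norm one quotient map $Q:\ell_1\to X$, under which every $x\in X$ has a preimage of norm at most $2\|x\|$. Our aim is to lift $P$ through $Q$.

For a finite sequence $\mathbf y=(y_k)$ in a sequence space put
\[\sq(\mathbf y)=\Big(\sum y_k^2\Big)^{1/2},\qquad g(\mathbf y)=\mathbb E\Big\|\sum\gamma_ky_k\Big\|,\]
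where the $\gamma_k$ are independent standard Gaussian variables. Then $\|\sq(\mathbf y)\|\le\sqrt{\pi/2}\,g(\mathbf y)$, with equality in $\ell_1$. On $S^1$ we also use the lattice seminorm
\[[y]=\sup\{\|Pz\|:|z|\le|y|\}\le\|P\|\|y\|.\]
From \eqref{pietsch} we obtain
\begin{equation}\label{gauss}
g(u\mathbf a)\le C\|u\|\|\sq(\mathbf a)\|_{L^q(\lambda)},\qquad g(P\mathbf y)\le C[\sq(\mathbf y)].
\end{equation}
For the second inequality, assume that the supports are finite and apply the first to $ua=P(a\cdot\sq(\mathbf y))$.

\begin{lem}\label{disj}
If $x_1,\dots,x_n\ge0$ have disjoint finite supports, then
\[\sum[x_i]\le C\Big(\sum\|x_i\|\Big)^{1-1/q}\Big\|\sum x_i\Big\|^{1/q}.\]
\end{lem}

\begin{proof}
Let the supports $E_i$ lie in $2^{\leqslant m}$, and let $\mu$ dominate $\sum x_i$ and have mass $\|\sum x_i\|$. For $s\in2^m$ put $\rho_i(s)=\max_{t\sqsubseteq s}x_i(t)/\mu(t)\le1$. By Lemma \ref{basic}(ii) and \eqref{pietsch},
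\[[x_i]\le C\sum_{s\in2^m}\mu(s)\rho_i(s)\lambda_s(E_i)^{1/q}.\]
With $q'$ conjugate to $q$, Lemma \ref{basic}(iii) gives
\[\sum_s\mu(s)\rho_i(s)^{q'}\le\int_0^1q'a^{q'-2}\|x_i\|\,da=q\|x_i\|.\]
Since $\sum_i\lambda_s(E_i)\le1$, H\"older's inequality in $(i,s)$ completes the proof.
\end{proof}

\begin{lem}\label{cluster}
For every $\ee>0$ there is $N$ with the following property. Let $\mathbf y=(y_k)_{k\le n}$ be a sequence in $S^1$ with $g(\mathbf y)\le1$. There are finitely many disjoint finite sets $E_c$, vectors $\xi_c\ge0$ supported in $E_c$, and vectors $h^c$ in the unit ball of $\ell_2^n$, such that
\begin{enumerate}
\item[(a)] $\sq(\mathbf y)\le\xi_c$ on $E_c$, $\|\sum\xi_c\|\le2$ and $\sum\|\xi_c\|\le N$;
\item[(b)] the vectors $r_k=y_k-\sum_ch_k^c\xi_c$ satisfy $\|\sq(\mathbf r)\|\le\ee$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\dd=\ee/4$. By Sudakov's minoration and Gaussian concentration \cite[Chapter 3]{LeT}, there is $N_0$ such that any $N_0$ points $h_i$ of a Euclidean unit ball at mutual distances greater than $\dd$ satisfy
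\[\mathbb P\big(\max_i|\langle h_i,\gamma\rangle|>2/\dd\big)\ge1/2.\]
Let $\mu$ dominate $Y=\sq(\mathbf y)$ and have mass at most $2$. Put $h^t=(y_k(t)/\mu(t))_k$. Proceeding from the root, call $t$ a \textit{centre} if $|h^t-h^c|>\dd$ for all centres $c\sqsubset t$.

Let $E$ be the antichain of those centres $t$ for which $\I(t)$ contains exactly $N_0$ centres. Apply Lemma \ref{basic}(iii) to $\sum\gamma_ky_k$ with $a=2/\dd$ and take expectations. This gives $\frac12\sum_{t\in E}\mu(t)\le\dd/2$. So the part of $Y$ on the nodes extending members of $E$ has norm at most $\dd$. Choose a finite set $F$ of the other nodes with $\|Y-Y1_F\|\le2\dd$.

Assign each $t\in F$ to a centre $c\sqsubseteq t$ with $|h^t-h^c|\le\dd$. Let $E_c$ be the set of nodes assigned to $c$, and put $\xi_c(t)=\mu(t)$ on $E_c$. Every branch contains fewer than $N_0$ of the centres used. Hence $\sum\|\xi_c\|\le\sum\mu(c)\le2N_0$, and (a) follows. Finally $\sq(\mathbf r)\le\dd\mu$ on $F$ and $\sq(\mathbf r)=Y$ elsewhere, which gives (b).
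\end{proof}

\begin{prop}\label{chain}
For every finite $F$ and $u:\ell_\infty(F)\to X$ there is $\tilde u:\ell_\infty(F)\to\ell_1$ with $Q\tilde u=u$ and $\|\tilde u\|\le C\|u\|$.
\end{prop}

\begin{proof}
First we show that every finite sequence $\mathbf y$ in $X$ has a lifting $\mathbf z$ with $g(\mathbf z)\le Cg(\mathbf y)$. Let $g(\mathbf y)=1$ and apply Lemma \ref{cluster}. Choose $\zeta_c$ with $Q\zeta_c=P\xi_c$ and $\|\zeta_c\|\le2\|P\|\|\xi_c\|$, and put $z_k=\sum_ch^c_k\zeta_c$. Then $g(\mathbf z)\le2\|P\|N$. Also $\mathbf y-Q\mathbf z=P\mathbf r$, and $g(P\mathbf r)\le1/2$ for a suitable $\ee$, by \eqref{gauss}. Iterating proves the claim.

The liftings of $u$ form a nonempty convex set. By separation in the finite dimensional space of functions on $\{-1,1\}^F$, it suffices to find, for each probability $\pi$ on $\{-1,1\}^F$, a lifting with $\int\|\tilde ux\|\,d\pi(x)\le C\|u\|$. Diagonalize
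\[\int x\otimes x\,d\pi=\sum a_k\otimes a_k,\]
with the $a_k$ linearly independent. Then $\sq(\mathbf a)=1$, so $g(u\mathbf a)\le C\|u\|$ by \eqref{gauss}. Lift $u\mathbf a$ to $\mathbf z$ as above, and choose a lifting $\tilde u$ with $\tilde ua_k=z_k$. Applying the Cauchy--Schwarz inequality in each coordinate of $\ell_1$, we get
\[\int\|\tilde ux\|\,d\pi\le\|\sq(\mathbf z)\|\le C\|u\|.\qedhere\]
\end{proof}

We now lift Gaussian sums term by term, without knowledge of the later terms.

\begin{prop}\label{adapted}
There is a rule assigning to each finite sequence $\mathbf y$ in $X$ a sequence $\mathbf z$ in $\ell_1$ such that $Q\mathbf z=\mathbf y$, $g(\mathbf z)\le Cg(\mathbf y)$, and $z_k$ depends only on $y_1,\dots,y_k$.
\end{prop}

\begin{proof}
By iteration, we may replace the condition $Q\mathbf z=\mathbf y$ by $g(\mathbf y-Q\mathbf z)\le g(\mathbf y)/2$. Fix $\eta>0$, to be specified at the end. Put $Y_k=\sq(y_1,\dots,y_k)$ and $Y=\sq(\mathbf y)$.

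We define functions $L_k$ on $2^{<\nn}$, starting with $L_0=0$. At step $k$ let $O_k=\{Y_k>2L_{k-1}\}$. Following a fixed enumeration of the finite sets, choose a maximal disjoint family of nonempty finite sets $E\subseteq O_k$ with
\[[Y_k1_E]\ge\eta\|Y_k1_E\|.\]
For each chosen $E$ we call $i=(k,E)$ an \textit{event} and put $x_i=Y_k1_E$. Let $L_k=Y_k$ on the chosen sets and $L_k=L_{k-1}$ elsewhere. Let $U_k$ be the part of $O_k$ outside the chosen sets. Then $Y_k\le2L_k$ outside $U_k$, and by maximality
\begin{equation}\label{light}
[Y_k1_E]\le\eta\|Y_k1_E\|\quad\text{for all finite }E\subseteq U_k.
\end{equation}

For $j\ge0$ let $x_i^j$ be the restriction of $x_i$ to $\{2^{-j-1}Y<x_i\le2^{-j}Y\}$. At a given node, the values of successive events more than double. So for fixed $j$ the vectors $x_i^j$ are disjoint, with sum at most $2^{-j}Y$. Let $\Sigma$ be the sum of the norms $\|x_i\|$ over any finite set of events. Lemma \ref{disj} gives
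\[\eta\Sigma\le\sum_j\sum_i[x_i^j]\le C\Sigma^{1-1/q}\sum_j(2^{-j}\|Y\|)^{1/q}.\]
Hence, summing over all events,
\begin{equation}\label{cost}
\sum_i\|x_i\|\le C\eta^{-q}g(\mathbf y).
\end{equation}

For an event $i$ with set $E$, use Proposition \ref{chain} to fix a lifting $\tilde u_i$ of the operator $a\mapsto P(ax_i)$ on $\ell_\infty(E)$, depending only on $x_i$, with $\|\tilde u_i\|\le C\|x_i\|$. Put $a_{k,i}(t)=y_k(t)/x_i(t)$ if $t\notin U_k$ and $i$ is the last event, up to step $k$, whose set contains $t$. Otherwise put $a_{k,i}(t)=0$. Since $Y_k\le2L_k$ outside $U_k$,
\[\sum_ka_{k,i}(t)^2\le4,\qquad\sum_ia_{k,i}x_i=y_k-y_k1_{U_k}.\]
Define $z_k=\sum_i\tilde u_ia_{k,i}$, which depends only on $y_1,\dots,y_k$. By Grothendieck's inequality, $\|\sq((\tilde u_ia_{k,i})_k)\|\le2K_G\|\tilde u_i\|$. Thus \eqref{cost} yields $g(\mathbf z)\le C\eta^{-q}g(\mathbf y)$.

It remains to estimate $y_k-Qz_k=Pv_k$, where $v_k=y_k1_{U_k}$. Scaling $\mathbf y$ does not change the sets $U_k$, so we may assume $g(\mathbf y)=1$. Apply Lemma \ref{cluster}, and put $\xi=\sum\xi_c$ and $U_k'=U_k\cap\{Y_k\ge\ee\xi\}$. The square function of $(y_k1_{U_k\setminus U_k'})_k$ is at most $\ee\xi$. Using $\sqrt a\le\ee+a/\ee$, we get
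\[\sq(\mathbf v)\le2\ee\xi+\sq(\mathbf r)+\frac1\ee\sum_c\sum_k(h^c_k)^2\xi_c1_{U_k'}.\]
By \eqref{light} and Lemma \ref{cluster}(a),
\[[\xi_c1_{U_k'}]\le\ee^{-1}[Y_k1_{U_k\cap E_c}]\le\ee^{-1}\eta\|\xi_c\|.\]
Now \eqref{gauss} gives $g(P\mathbf v)\le C(\ee+\eta N\ee^{-2})$. Choosing first $\ee$ and then $\eta$ makes this at most $1/2$.
\end{proof}

For $0\le w\in\ell_1$, let $\mathcal H_w$ be the Hilbert space of sequences $z$, supported in the support of $w$, with $|z|_w^2=\sum_jz(j)^2/w(j)<\infty$. For $y\in X$ put
\[|y|_w=\inf\{|z|_w:z\in\mathcal H_w,\ Qz=y\}\in[0,\infty].\]
These quantities decrease as $w$ increases. Moreover $\|z\|\le\|w\|^{1/2}|z|_w$, and therefore $\|y\|\le\|w\|^{1/2}|y|_w$.

\begin{lem}\label{weights}
There are strictly positive weights $\nu_s$ on $\I(s)$ and vectors $0\le w_s\in\ell_1$, $s\in2^{<\nn}$, such that
\begin{enumerate}
\item[(i)] if $t\sqsubseteq s$, then $w_t\le w_s$, and $\nu_t\le\nu_s$ on $\I(t)$;
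\item[(ii)] $\|\nu_s\|_1+\|w_s\|\le C$;
\item[(iii)] $|Px|_{w_s}\le\|x\|_{L^2(\nu_s)}$ for all $x$ supported in $\I(s)$.
\end{enumerate}
\end{lem}

\begin{proof}
We maintain a weight $\nu$ and a finite sequence $\mathbf y$ in $X$. Both are initially empty, and each node inherits them from its immediate predecessor. We always put $w=\sq(\mathbf z)$, where $\mathbf z$ is given by Proposition \ref{adapted}. Appending a vector $y$ to $\mathbf y$ replaces $w$ by $w'=(w^2+z^2)^{1/2}$, where $Qz=y$. So
\begin{equation}\label{incr}
|y|_{w'}^2\le\sum_j\frac{w'(j)^2-w(j)^2}{w'(j)}\le2(\|w'\|-\|w\|).
\end{equation}

At the node $s$ we first append $2^{-|s|}Pe_s$ and set $\nu(s)=2^{-|s|}$. Now $x\mapsto|Px|_w^2$ is a finite quadratic form on the vectors supported in $\I(s)$. Let $\nu^0$ be the present weight, and let $\tau$ be the trace of this form in $L^2(\nu^0)$. Choose $c>0$ with
\[c^2\le\min\nu^0,\qquad2\tau c^2\le2^{-|s|}.\]
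We then repeat the following \textit{update}. Let $K$ be the maximum of $|Px|_w$ on the unit ball of $L^2(\nu)$. If $K\le1$, we stop and put $\nu_s=\nu$, $w_s=w$. Otherwise we choose $x$ with $\|x\|_{L^2(\nu)}=c$ and $|Px|_w=Kc$, append $Px/K$, and replace $\nu$ by $(1+x^2)\nu$. Note that $\|x\|_\infty\le1$, and that $\|\nu\|_1$ increases by $c^2$. It suffices to prove that (ii) holds at every moment, for then the procedure stops.

Call an update \textit{exceptional} if $\|w\|$ increases by less than $c^2/8$. For such an update, \eqref{incr} gives
\[|Px|_w^2-|Px|_{w'}^2\ge\tfrac34K^2c^2\ge\tfrac34\|x\|^2_{L^2(\nu^0)}.\]
So the trace of the form drops by at least $3/4$. There are therefore at most $2\tau$ exceptional updates at $s$, and together they add at most $2^{-|s|}$ to $\|\nu\|_1$. Summing along $\I(s)$, we have at every moment
\begin{equation}\label{nu}
\|\nu\|_1\le4+8\|w\|.
\end{equation}

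Fix a moment at the node $s$, and number all the updates made so far along $\I(s)$. Let $x_k$ and $K_k$ belong to update $k$, and let $\nu^{(k)}$ be the weight just before it. Write $x_k=x_k'+x_k''$, where $x''_k$ is the restriction of $x_k$ to $\{\nu^{(k)}<\lambda_s\}$. An update at most doubles the weight, so
\[\sum_k|Px_k''/K_k|_w^2\le\sum_k\|x_k''\|^2_{L^2(\nu^{(k)})}\le\sum_t2\lambda_s(t)=2.\]
Since $|\cdot|_w$ is Hilbertian, $g((Px_k''/K_k)_k)\le(2\|w\|)^{1/2}$.

Next, $a^2\le2\log(1+a^2)$ for $|a|\le1$. Hence, whenever $\lambda_s(t)>0$,
\[\sum_kx_k'(t)^2\le2\log^+\big(\nu(t)/\lambda_s(t)\big).\]
As $(\log^+a)^{q/2}\le Ca$ and $K_k>1$, \eqref{gauss} gives $g((Px_k'/K_k)_k)\le C\|\nu\|_1^{1/q}$. The vectors $2^{-|t|}Pe_t$ contribute at most $2\|P\|$ to $g(\mathbf y)$. Altogether, by \eqref{nu},
\[\|w\|\le Cg(\mathbf y)\le C\big(1+\|w\|^{1/2}+(4+8\|w\|)^{1/q}\big).\]
Thus $\|w\|\le C$, and \eqref{nu} gives (ii).
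\end{proof}

We recall Parrott's theorem \cite{Pa}. \textit{Let $\mathcal K_0$ be a subspace of a Hilbert space $\mathcal K$, and let $\Pi$ be an orthogonal projection on a Hilbert space $\mathcal H$. If $U:\mathcal K_0\to\mathcal H$ and $V:\mathcal K\to\Pi\mathcal H$ are contractions with $\Pi U=V|_{\mathcal K_0}$, then $U$ extends to a contraction $\tilde U:\mathcal K\to\mathcal H$ with $\Pi\tilde U=V$.}

\begin{proof}[Proof of Theorem \ref{t2}]
We choose $z_s\in\ell_1$, by induction on $|s|$, so that
\begin{equation}\label{final}
Qz_s=Pe_s,\qquad\Big|\sum_{t\sqsubseteq s}x(t)z_t\Big|_{w_s}\le\|x\|_{L^2(\nu_s)}.
\end{equation}
Let $\mathcal K=L^2(\nu_s)$, and let $\mathcal K_0$ consist of the vectors vanishing at $s$. Let $\Pi$ be the orthogonal projection on $\mathcal H=\mathcal H_{w_s}$ with kernel $\mathcal H\cap\ker Q$. By the inductive hypothesis and Lemma \ref{weights}(i), $Ux=\sum_{t\sqsubset s}x(t)z_t$ is a contraction on $\mathcal K_0$. Let $Vx$ be the preimage of $Px$ with least norm in $\mathcal H$. By Lemma \ref{weights}(iii), $V$ is a contraction into $\Pi\mathcal H$, and $\Pi U=V$ on $\mathcal K_0$. Then $z_s=\tilde Ue_s$ satisfies \eqref{final}.

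For a chain vector $x$ supported in $\I(s)$, we obtain
\[\Big\|\sum_tx(t)z_t\Big\|\le\|w_s\|^{1/2}\|\nu_s\|_1^{1/2}\le C.\]
By Lemma \ref{basic}(ii), $e_s\mapsto z_s$ defines an operator $\tilde P:S^1\to\ell_1$ with $\|\tilde P\|\le C$ and $Q\tilde P=P$. Hence $X$ embeds complementably in $\ell_1$. If $X$ is infinite dimensional, it is isomorphic to $\ell_1$ by Pe\l czy\'nski's theorem \cite{LT}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
The bound on $\tilde P$ holds for $X$ of any dimension and depends only on $\|P\|$, $q$ and $\kappa$. So uniformly complemented copies of $\ell_2^n$ in $S^1$ would give uniform factorizations of the identities of $\ell_2^n$ through $\ell_1$. This contradicts Grothendieck's theorem.
\end{proof}

\begin{rem}
Our results do not describe all the complemented subspaces of $S^1$. We do not know whether those with an unconditional basis are isomorphic to spans of subsets of the basis of $S^1$. Nor do we know whether every infinite dimensional one which does not contain $\ell_1$ is isomorphic to $c_0$.
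\end{rem}

\end{document}
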